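\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sw}{\mathrm{Sw}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\olog}{\omega_{\log}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}

\title{A Local Miyaoka--Yau Inequality for Wildly Ramified Curves}
\author{Claude}
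\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a curve of genus $g\geq 2$ over a complete discretely valued field with algebraically closed residue field. Comparing its minimal regular model with its stable model gives two local Chern numbers $c_1^2$ and $c_2$. We prove that $\frac{1}{11}c_2\leq c_1^2\leq 2c_2$, in equal and in mixed characteristic, with no tameness assumption. Both bounds are attained by wildly ramified curves. We deduce sharp bounds for the base change conductor of a Jacobian in terms of the Artin conductor of the curve, and the inequality $K_X^2\leq 8\chi(\cO_X)$ for generically smooth isotrivial fibrations of genus $g\geq 2$ in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}\label{IntroductionSection}
This paper measures how the invariants of a curve over a local field change under semistable reduction. We want bounds that are sharp and that hold however wild the reduction is.

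\subsection{Overview}
The Chern numbers of a surface fibred in curves split into two parts. The first depends only on the induced map to the moduli space of stable curves. The second is a sum of local Chern numbers $c_1^2$ and $c_2$, one pair for each fibre that is not semistable. Over the complex numbers, Tan \cite{Tan2} proved that every fibre satisfies the inequality of Miyaoka--Yau type $c_1^2\leq 2c_2$, and Lu and Tan \cite{LT} asked whether $c_1^2\geq\frac{1}{11}c_2$. In that setting both numbers can be read off the dual graph of a normal crossings model.

The same definitions make sense for surfaces in characteristic $p$ and for arithmetic surfaces, but there the graph no longer determines the answer. The number $c_2$ contains a Swan conductor, the stable model may have components and nodes that the regular model does not see, and the two models are separated by wild quotient singularities. Moreover, the global Miyaoka--Yau inequality is false in characteristic $p$ (\cite{Szp}), so it is not clear that the local one should survive.

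The question has an arithmetic form too. For an elliptic curve, the base change conductor of Chai is determined by the Artin conductor and the valuation of the $j$-invariant. Halle and Nicaise \cite{HN} asked whether in higher genus it can likewise be expressed through the Artin conductor and a measure of potential degeneration. By Noether's formula, the natural error term is $c_1^2$.

We show that the complex bounds hold without any correction for wild ramification. Our main result is the following.

\emph{Let $K$ be a complete discretely valued field with algebraically closed residue field of any characteristic, and let $C/K$ be a curve of genus at least $2$. Then
\begin{enumerate}[label=(\roman*)]
\item $c_1^2(C)\leq 2c_2(C)$,
\item $c_1^2(C)\geq \frac{1}{11}c_2(C)$.
\end{enumerate}}

The result is local and gives no bound on the modular part. What it shows is that, when a generically smooth fibration has $K_X^2>8\chi(\cO_X)$, the excess always comes from moduli and never from wild fibres.

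\subsection{Main results}
Let $K$ be a complete field with normalised discrete valuation $v$, ring of integers $O_K$ and algebraically closed residue field $k$ of characteristic $p\geq 0$. We extend $v$ to $\bar K$ without rescaling it. Let $C/K$ be a smooth projective geometrically connected curve of genus $g\geq 2$, with Jacobian $J$ and minimal regular model $\cC/O_K$. Fix a finite Galois extension $L/K$, of degree $e$, such that $C_L$ has a stable model $\cY/O_L$. We write $\omega$ for relative dualising sheaves, $\chi_{\mathrm{top}}$ for the $\ell$-adic Euler characteristic, and $\Sw$ for the Swan conductor of $H^1(C_{\bar K},\Q_\ell)$, where $\ell\neq p$.

\begin{defn}\label{KappaDefinition}
Let $\cX/O_K$ be a regular model of $C$. Its \textit{Artin conductor}\footnote{This is the non-negative integer usually denoted by $-\mathrm{Art}(\cX)$.} is
\[\delta(\cX)=\chi_{\mathrm{top}}(\cX_s)-(2-2g)+\Sw.\]
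Let $\cL$ be a line bundle on $\cX$ extending $\Omega^1_{C/K}$. Choose a regular model $\cW$ of $C_L$ mapping to $\cX$ and to $\cY$. On $\cW$ we have $\cL=\omega_{\cY}(V)$ for a vertical divisor $V$, and we set
\[\kappa(\cL)=\tfrac{1}{e}\big(2\,\omega_\cY\cdot V+V^2\big).\]
\end{defn}

Thus $\kappa(\cL)$ is the local difference between the self-intersections of $\cL$ and $\omega_\cY$.

\begin{defn}\label{ChernDefinition}
Let $\mathcal{J}$ and $\mathcal{J}_L$ be the N\'eron models of $J$ and $J_L$. Define:
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l@{\quad}l@{$\;=\;$}l|}
\hline
stable discriminant & $\delta^\st$ & $\frac1e\cdot$(sum of the thicknesses of the nodes of $\cY$)\\
first Chern number & $c_1^2(C)$ & $\kappa(\omega_\cC)$\\
second Chern number & $c_2(C)$ & $\delta(\cC)-\delta^\st$\\
base change conductor & $c(J)$ & $\frac1e\cdot\mathrm{length}_{O_L}\big(\Lie\mathcal{J}_L/(\Lie\mathcal{J}\otimes O_L)\big)$\\
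\hline
\end{tabular}
\end{center}
\end{defn}

These rational numbers are independent of $L$ and $\cW$. They satisfy Noether's formula $c_1^2(C)+c_2(C)=12\,c(J)$ (Lemma \ref{NoetherLemma}).

\begin{thm}[Theorem \ref{MiyaokaYauTheorem}]\label{UpperIntroductionTheorem}
We have $c_1^2(C)\leq 2c_2(C)$. If equality holds, then the special fibre $\cC_s$ is a multiple of a reduced curve with at most nodal singularities.
\end{thm}

\begin{thm}[Theorem \ref{LowerTheorem}]\label{LowerIntroductionTheorem}
Let $t$ be the length of the torsion submodule of $H^1(\cC,\cO_\cC)$. Then $c_1^2(C)\geq c(J)+2t$. In particular, $c_1^2(C)\geq\frac{1}{11}c_2(C)$.
\end{thm}

For an elliptic curve one has $c(J)=\frac{1}{12}(\delta(\cC)-\delta^\st)$, see \cite{HN}. The two theorems give the replacement of this formula in higher genus.

\begin{cor}[Corollary \ref{ConductorCorollary}]
We have
\[\tfrac{1}{11}\big(\delta(\cC)-\delta^\st\big)\leq c(J)\leq\tfrac14\big(\delta(\cC)-\delta^\st\big).\]
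In particular $\delta^\st\leq\delta(\cC)$, with equality if and only if $C$ is semistable.
\end{cor}

Summing over the fibres of a fibration, we obtain global statements. One of them is the following; for number fields see Corollary \ref{NumberFieldCorollary}.

\begin{cor}[Corollary \ref{SurfaceCorollary}]
Let $X$ be a smooth projective surface over an algebraically closed field of any characteristic. Suppose $X$ has an isotrivial fibration with smooth generic fibre of genus at least $2$. Then $K_X^2\leq 8\chi(\cO_X)$.
\end{cor}

\subsection{Examples}\label{ExamplesSubsection}
The first example shows that the special fibre does not determine the Chern numbers, and that Theorem \ref{LowerIntroductionTheorem} is sharp for a wild curve.

\begin{exa}
Let $p$ be odd, let $K$ be the completion of $\Q_p^{nr}$, and let
\[C_p:\ y^2=(x^3-p)(x^2-1).\]
The Weierstrass model is regular, and its special fibre is an integral curve of geometric genus $1$ with one cusp. Let $r$ be a root of $x^3-p$ and let $d$ be the valuation of the difference of two such roots. The stable fibre consists of two elliptic curves meeting at one node, and $\delta^\st=d/2$. The lattices of regular differentials of $\cC$ and $\cY$ have bases
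\[\frac{dx}{y},\ \frac{x\,dx}{y}\qquad\text{and}\qquad\frac{a\,dx}{y},\ \frac{(x-r)\,dx}{y},\qquad\text{where }v(a)=d/2.\]
Hence $c(J)=d/2$. The Swan conductor is that of the permutation representation on the roots of $x^3-p$. We obtain:
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
& $d$ & $\Sw$ & $\delta(\cC)$ & $\delta^\st$ & $c(J)$ & $c_1^2$ & $c_2$\\
\hline
$p\geq5$ & $\frac13$ & $0$ & $2$ & $\frac16$ & $\frac16$ & $\frac16$ & $\frac{11}{6}$\\
\hline
$p=3$ & $\frac56$ & $3$ & $5$ & $\frac5{12}$ & $\frac5{12}$ & $\frac5{12}$ & $\frac{55}{12}$\\
\hline
\end{tabular}
\end{center}
In both rows $c_2=11c_1^2$.
\end{exa}

The second example shows that Theorem \ref{UpperIntroductionTheorem} is sharp for wild curves in every positive residue characteristic.

\begin{exa}
Let $p>0$ and let $L/K$ be cyclic of degree $p$, with different $\mathfrak{D}$. Let $H/O_K$ be a smooth projective curve of genus $h\geq2$ with ordinary special fibre, and let $H'\to H$ be a connected \'etale cyclic cover of degree $p$. The group $\Z/p\Z$ acts diagonally and freely on $\cY=H'\times_{O_K}O_L$. The quotient $\cC$ is the minimal regular model of a curve $C$ with $2g-2=p(2h-2)$, and $\cC_s=pH_s$.

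Since $\cY\to\cC$ is \'etale, $\omega_\cC$ pulls back to $\mathfrak{D}^{-1}\omega_\cY$. Hence $c_1^2(C)=2(2g-2)v(\mathfrak{D})$. The representation $H^1(C_{\bar K},\Q_\ell)$ is the sum of two trivial characters and $2h-2$ copies of the regular representation of $\Gal(L/K)$, whose Swan conductor is $p\,v(\mathfrak{D})-(p-1)$. As $\delta^\st=0$, we find $c_2(C)=(2g-2)v(\mathfrak{D})$. Thus $c_1^2(C)=2c_2(C)$.
\end{exa}

\subsection{Related works}\label{RelatedWorksSubsection}
For complex fibrations, the numbers $c_1^2$ and $c_2$ were introduced and computed by Tan \cite{Tan1}, \cite{Tan2}, after work of Beauville and Xiao. Theorem \ref{UpperIntroductionTheorem} in that case is \cite[Theorem 3.4]{Tan2}. The inequality $K_X^2\leq8\chi(\cO_X)$ for complex isotrivial fibrations is due to Serrano \cite{Ser} and Tan \cite{Tan2}.

The complex case of Theorem \ref{LowerIntroductionTheorem} is a question of Lu and Tan \cite[p.~3395]{LT}. Enokizono \cite{Eno} proved it for fibres satisfying the Morsification conjecture, and he reports that Cheng and Lu have answered the question in a preprint, which we have not seen. We therefore claim no novelty for either inequality in residue characteristic $0$.

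In positive residue characteristic, Saito \cite{Sai} identified the Artin conductor with the order of Deligne's discriminant. Halle and Nicaise \cite{HN} compared it with the base change conductor in genus $1$ and discussed genus $2$. Eriksson, Halle and Nicaise \cite{EHN} study the base change conductor of a Jacobian through intersection theory and quotient singularities, and the identities of \S\ref{ChernSection} belong to the same circle of ideas. We do not know of an earlier proof of either inequality for wildly ramified curves of arbitrary genus.

Our main external ingredient is the logarithmic conductor formula of Kato and Saito \cite{KS}. We treat metrics on differential forms as piecewise affine functions on a Berkovich curve, as in Temkin \cite{Tem} and Baker--Nicaise \cite{BN}. Restricting the slopes of such a function by a Laurent expansion on an annulus is a technique of Cohen, Temkin and Trushin \cite{CTT}. The multiplication of filtered spaces of differentials in \S\ref{QuadraticSection} is a local version of the method used for slope inequalities in \cite{Xia} and \cite{CH}. The blow-up count in \S\ref{NormalCrossingsSection} is modelled on \cite{Tan2}.

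\subsection{Strategy and outline of the paper}
We never resolve a quotient singularity and we never compute the stable model. The proof of Theorem \ref{UpperIntroductionTheorem} has the following steps.
\begin{itemize}
\item We pass to a normal crossings model $\cX$, and split $2\delta(\cC)-c_1^2(C)$ into a combinatorial term and a logarithmic term.
\item We write the logarithmic term as the sum of two Dirichlet energies and a non-negative integral on the Berkovich curve.
\item The number $\delta^\st$ is the length of the stable skeleton. We show that the combinatorial term is at least twice the length of the part lying over the skeleton of $\cX$.
\item We show that the logarithmic term is at least twice the length of the remaining part. The key point is that an exact form has no residue on an annulus.
\end{itemize}

In \S\ref{ChernSection} we express the Chern numbers as indices of lattices, and in \S\ref{QuadraticSection} we use this to prove Theorem \ref{LowerIntroductionTheorem}. The first step above is carried out in \S\ref{NormalCrossingsSection} and the others in \S\ref{SkeletaSection}. The consequences are collected in \S\ref{ConsequencesSection}. Appendix \ref{SwanAppendix} recalls the form of the Kato--Saito formula that we need.

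\subsection{Notation}
All models are projective and flat, and we omit pull-backs of line bundles and divisors from the notation.
\begin{center}
\begin{tabular}{l@{\qquad}l}
$K,v,O_K,k$ & base field, valuation, ring of integers, residue field\\
$\C_K,G_K$ & completion of $\bar K$, absolute Galois group of $K$\\
$\cC,\cY$ & minimal regular model over $O_K$, stable model over $O_L$\\
$\delta,\kappa,\delta^\st$ & see Definitions \ref{KappaDefinition} and \ref{ChernDefinition}\\
$\lambda_n,\chi_n$ & determinant of cohomology of $\omega^{n}$ and its index (\S\ref{ChernSection})\\
$\cX,D,b$ & normal crossings model, reduced fibre, number of blow-ups (\S\ref{NormalCrossingsSection})\\
$\nu,w(q)$ & number of nodes of $D$, weight of a node (\S\ref{NormalCrossingsSection})\\
$\Omega,\olog$ & logarithmic differentials of $\cX$ and their determinant (\S\ref{NormalCrossingsSection})\\
$\Sigma,\Gamma,T$ & metric graphs in the Berkovich curve $Z$ (\S\ref{SkeletaSection})\\
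$\mu$ & canonical measure of the stable model (\S\ref{PotentialSubsection})\\
$\phi,\rho,u$ & functions on $Z$ comparing $\Omega$, $\olog$ and $\omega_\cY$ (\ref{FunctionsDefinition})
\end{tabular}
\end{center}

\section{Chern numbers}\label{ChernSection}
We begin with the interpretation of the invariants of Definition \ref{ChernDefinition} in terms of lattices.

\begin{nt}
If $\Lambda,\Lambda'$ are $O_L$-lattices in the same $L$-vector space and $A$ is a linear automorphism with $A\Lambda=\Lambda'$, write $[\Lambda:\Lambda']=v(\det A)$. This is non-negative when $\Lambda'\subseteq\Lambda$. For a regular or stable model $\mathcal{Z}$, let $\lambda_n(\mathcal{Z})=\det R\Gamma(\mathcal{Z},\omega_{\mathcal{Z}}^{n})$. Set
\[\chi_n=[\lambda_n(\cC)\otimes O_L:\lambda_n(\cY)].\]
\end{nt}

By Grothendieck duality $\lambda_1\simeq\lambda_0=(\det H^1(\cO))^{-1}$, so $\chi_0=\chi_1$.

\begin{lem}\label{NoetherLemma}
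We have
\[\chi_1=c(J),\qquad\chi_2-\chi_1=c_1^2(C),\qquad13\chi_1-\chi_2=c_2(C).\]
In particular, $c_1^2(C)+c_2(C)=12\,c(J)$.
\end{lem}
\begin{proof}
By \cite[Theorem 3.1]{LLR}, the kernel and the cokernel of the canonical map $H^1(\cC,\cO_\cC)\to\Lie\mathcal{J}$ have the same length. Hence $\lambda_1(\cC)=(\det\Lie\mathcal{J})^{-1}$. Since $H^1(\cY,\cO_\cY)=\Lie\mathcal{J}_L$, the first equality follows.

The Deligne pairing satisfies $\langle\omega,\omega\rangle\simeq\lambda_2\otimes\lambda_1^{-2}\otimes\lambda_0$, compatibly with base change (\cite{Del}). It is invariant under birational pull-back. Twisting one argument by a vertical divisor changes it by the intersection number of that divisor with the other argument. Therefore
\[\chi_2-\chi_1=[\langle\omega_\cC,\omega_\cC\rangle\otimes O_L:\langle\omega_\cY,\omega_\cY\rangle]=\kappa(\omega_\cC).\]

Finally, Mumford's isomorphism identifies $\lambda_2$ and $\lambda_1^{13}$ on the generic fibre. By \cite[Theorem 1]{Sai}, for a regular model the first lattice is contained in the second, with colength equal to the Artin conductor. Apply this to $\cC$ and to the minimal resolution of $\cY$. The latter has the same $\lambda_n$ as $\cY$, and its Artin conductor over $L$ is $e\,\delta^\st$. Subtracting gives the third equality.
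\end{proof}

\begin{rem}\label{BlowUpRemark}
If $N$ is a vertical divisor on a regular model $\cX$, the projection formula gives
\[\kappa(\cL(N))=\kappa(\cL)+2\,\cL\cdot N+N^2.\]
In particular, blowing up a closed point of $\cX$ decreases $\kappa(\omega_\cX)$ by $1$. It increases $\delta(\cX)$ by $1$.
\end{rem}

\section{Quadratic differentials}\label{QuadraticSection}
By Lemma \ref{NoetherLemma}, the inequality $c_1^2(C)\geq c(J)$ says that $\chi_2\geq2\chi_1$. We prove it by multiplying differentials. For $n\geq1$ let
\[\Lambda_n=H^0(\cC,\omega_\cC^n)\otimes O_L,\qquad\Lambda_n^\st=H^0(\cY,\omega_\cY^n).\]

\begin{lem}\label{InclusionLemma}
We have $\Lambda_n^\st\subseteq\Lambda_n$ for every $n\geq1$.
\end{lem}
\begin{proof}
Let $\cC'=\cC\times_{O_K}O_L$, and let $\cW$ be a regular model of $C_L$ dominating $\cC'$ and $\cY$. The singularities of $\cY$ are rational double points, so every $\alpha\in\Lambda_n^\st$ is a section of $\omega_\cW^n$. Over a generic point $\xi$ of $\cC'_s$ the morphism $\cW\to\cC'$ is finite. By duality, the direct image of $\omega_\cW$ at $\xi$ is $\mathfrak{c}\,\omega_{\cC',\xi}$, where the conductor $\mathfrak{c}$ is an ideal both of $\cO_{\cC',\xi}$ and of its normalisation. Hence $\alpha\in\mathfrak{c}^n\omega_{\cC',\xi}^n\subseteq\omega_{\cC',\xi}^n$. Thus $\alpha$ is regular in codimension $1$ on the Cohen--Macaulay scheme $\cC'$, and so it is regular everywhere.
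\end{proof}

\begin{lem}\label{VanishingLemma}
We have $H^1(\cC,\omega_\cC^2)=0$. Hence $\chi_2=[\Lambda_2:\Lambda_2^\st]$.
\end{lem}
\begin{proof}
Write $F=\cC_s$. By Nakayama's lemma and duality, it is enough to show that $H^0(F,\omega_\cC^{-1})=0$. Suppose $s$ is a non-zero section. Let $A$ be maximal among the divisors with $0\leq A\leq F$ and $s|_A=0$, and put $B=F-A>0$. For every component $E$ of $B$, the restriction $s|_{A+E}$ gives a non-zero section of $\omega_\cC^{-1}(-A)|_E$. Therefore $\omega_\cC\cdot E\leq-A\cdot E=B\cdot E$. Summing over $B$, we get
\[0\leq\omega_\cC\cdot B\leq B^2\leq0,\]
where the first inequality holds because $\cC$ is minimal. So $B^2=0$, and $B$ is a positive rational multiple of $F$. But then $\omega_\cC\cdot B>0$, a contradiction. The last assertion follows, since $H^1(\cY,\omega_\cY^2)=0$ by \cite[Theorem 1.2]{DM}.
\end{proof}

\begin{thm}\label{LowerTheorem}
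Let $t$ be the length of the torsion submodule of $H^1(\cC,\cO_\cC)$. Then $c_1^2(C)\geq c(J)+2t$. In particular, $c_1^2(C)\geq\frac1{11}c_2(C)$.
\end{thm}
\begin{proof}
By Lemma \ref{InclusionLemma} there are a basis $\alpha_1,\dots,\alpha_g$ of $\Lambda_1^\st$ and elements $a_i\in O_L$, with $v(a_1)\geq\dots\geq v(a_g)\geq0$, such that the $a_i^{-1}\alpha_i$ form a basis of $\Lambda_1$. The module $H^0(\cC,\omega_\cC)$ is the dual of $H^1(\cC,\cO_\cC)$, so $\lambda_1(\cC)$ has colength $t$ in $\det H^0(\cC,\omega_\cC)$. Hence
\[\textstyle\sum_iv(a_i)=\chi_1+t.\]

Let $W_i\subseteq H^0(\cY_s,\omega_{\cY})$ be the span of the reductions of $\alpha_1,\dots,\alpha_i$. It has dimension $i$. As $k$ is infinite, there is $w\in W_i$ that is non-zero on every component of $\cY_s$ on which some element of $W_i$ is non-zero. Since $\cY_s$ is reduced, multiplication by $w$ is injective on $W_i$. Therefore the reductions of the products $\alpha_j\alpha_l$, with $j,l\leq i$, span a space of dimension at least $i$.

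We can thus choose inductively $\beta_1,\dots,\beta_g$, with linearly independent reductions, such that $\beta_i=\alpha_j\alpha_l$ for some $j,l\leq i$. They are part of a basis of $\Lambda_2^\st$, and $a_i^{-2}\beta_i\in\Lambda_2$. Lemmas \ref{InclusionLemma} and \ref{VanishingLemma} now give
\[\textstyle\chi_2\geq2\sum_iv(a_i)=2\chi_1+2t.\]
Both assertions follow from Lemma \ref{NoetherLemma}.
\end{proof}

\section{Normal crossings model}\label{NormalCrossingsSection}
A \textit{node} of a reduced curve on a regular surface is a point of multiplicity $2$ with two distinct tangents. Starting from $\cC$, blow up one at a time the singular points of the reduced special fibre that are not nodes. By embedded resolution of curves (\cite[\S9.2]{Liu}) the process stops. Then blow up the nodes at which a component meets itself. We get a regular model $\cX$ with strict normal crossings, which we fix from now on.

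\begin{nt}
Let $b$ be the total number of blow-ups. Write $\cX_s=\sum m_iE_i$ and $D=\sum E_i$, and let $\nu$ be the number of nodes of $D$. If the two branches at a node $q$ have multiplicities $m$ and $m'$ in the special fibre, the \textit{weight} of $q$ is
\[w(q)=\frac{\gcd(m,m')^2}{mm'}.\]
\end{nt}

Note that $w(q)\leq1$, and that $w(q)\leq\min\{\frac12,\frac{m}{m'}\}$ if $m<m'$.

\begin{lem}\label{CombinatorialLemma}
We have
\[2\nu-D^2-3b\ \geq\ 2\sum_qw(q),\]
where $q$ runs through the nodes of $D$. If equality holds, then $\cC_s$ is a multiple of a reduced curve with at most nodal singularities.
\end{lem}
\begin{proof}
Blowing up a point where the reduced fibre has multiplicity $r$ decreases its self-intersection by $(r-1)^2$. So blowing up a node increases each of $\nu$, $-D^2$ and $b$ by $1$. It also preserves the sum of the weights, because
\[\frac{1}{m(m+m')}+\frac{1}{m'(m+m')}=\frac1{mm'}.\]
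Hence we may ignore the second stage of the construction and assume that no centre is a node. Let $r_1,\dots,r_b\geq2$ be the multiplicities of the reduced fibre at the successive centres, and let $D_0=(\cC_s)_{\mathrm{red}}$. Then
\[-D^2=-D_0^2+\textstyle\sum_j(r_j-1)^2.\]

Call a node \textit{new} if it lies on an exceptional curve. Each connected component of the exceptional locus meets the strict transform of $D_0$, so there are at least $b$ new nodes. Since $r_j\geq2$, each exceptional curve has strictly larger multiplicity in the special fibre than every component through its centre. Thus the two multiplicities at a new node are different, and its weight is at most $\frac12$. It follows that $2\nu-2\sum w(q)\geq b$, and so
\begin{equation}\label{CountEquation}
2\nu-D^2-3b-2\sum_qw(q)\ \geq\ -D_0^2+\sum_j\big((r_j-1)^2-2\big).
\end{equation}

We have $D_0^2\leq0$. In the last sum a centre of multiplicity $2$ contributes $-1$, and any other centre contributes at least $2$. Let $q$ be a centre of multiplicity $2$. Its tangent cone is a double line, so the strict transform meets the exceptional curve in a single point $q'$, with intersection number $2$. If the strict transform is singular at $q'$, then $q'$ is a centre of multiplicity at least $3$. Otherwise two regular branches are tangent at $q'$, and blowing up $q'$ produces a centre of multiplicity $3$. Thus every centre of multiplicity $2$ lies one or two steps below a centre of multiplicity at least $3$. Each of the latter is reached from at most two of the former. Hence the right-hand side of (\ref{CountEquation}) is non-negative.

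Suppose $b>0$. By the previous paragraph the last centre has multiplicity at least $3$. Its exceptional curve meets at least three branches transversally, and its multiplicity is the sum of theirs. So some new node has weight at most $\frac13$, and (\ref{CountEquation}) is strict. Equality in the lemma therefore forces $b=0$ and $D_0^2=0$. This means that $D_0$ has only nodes and that $\cC_s$ is a multiple of $D_0$.
\end{proof}

\begin{nt}\label{LogNotation}
Let $\Omega$ be the sheaf of relative logarithmic differentials of $\cX/O_K$, for the log structures given by $D$ and by the closed point of $\operatorname{Spec}O_K$. Let $x,y$ be regular parameters at a closed point, such that $D$ is given by $x=0$ or by $xy=0$. Then $\Omega$ is generated at that point by $dx/x$ and $dy$ in the first case, and by $dx/x$ and $dy/y$ in the second. The determinant of $\Omega$ is the line bundle
\[\olog=\omega_\cX(D-\cX_s).\]
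The identity of $\Omega^1_{C/K}$ extends to a map $\Omega\to\olog$. Its image is $\mathcal{I}\olog$, for an ideal sheaf $\mathcal{I}$ that is trivial on the generic fibre.
\end{nt}

\begin{lem}\label{SplittingLemma}
We have
\[2\delta(\cC)-c_1^2(C)=\big(2\nu-D^2-3b\big)+\big(2\,\Sw-\kappa(\olog)\big).\]
\end{lem}
\begin{proof}
Let $N=\cX_s-D$, and let $E_i^\circ$ be the complement of the nodes in $E_i$. Adjunction gives $\olog\cdot E_i=-\chi_{\mathrm{top}}(E_i^\circ)$. Hence $\chi_{\mathrm{top}}(\cX_s)=\nu-\olog\cdot D$. As $\olog\cdot\cX_s=2g-2$, we get
\[\delta(\cX)=\nu+\olog\cdot N+\Sw.\]
On the other hand $\omega_\cX=\olog(N)$ and $N^2=D^2$. By Remark \ref{BlowUpRemark},
\[\kappa(\omega_\cX)=\kappa(\olog)+2\,\olog\cdot N+D^2\]
and $2\delta(\cC)-c_1^2(C)=2\delta(\cX)-\kappa(\omega_\cX)-3b$. Substituting gives the formula.
\end{proof}

\section{Skeleta}\label{SkeletaSection}
We now compare the two terms of Lemma \ref{SplittingLemma} with $\delta^\st$. By the existence and uniqueness of the stable hull (\cite{Liu06}), after enlarging $L$ we can find a regular semistable model $\cW$ of $C_L$, with an action of $\Gal(L/K)$, that maps to the blow-up of $\cX$ along $\mathcal{I}$. It also maps to $\cY$. Define vertical divisors $R$ and $V$ on $\cW$ by
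\[\mathcal{I}\cO_\cW=\cO_\cW(-R),\qquad\olog=\omega_\cY(V).\]

\subsection{Potential theory}\label{PotentialSubsection}
Let $Z$ be the Berkovich analytification of $C\times_K\C_K$. We refer to \cite{BPR} for its structure. For $z\in Z$, let $v_z$ be the corresponding semivaluation, extending $v$, and measure lengths in $Z$ accordingly. We will use the \textit{slope formula}: for a non-zero rational function $h$, the function $z\mapsto v_z(h)$ is piecewise affine with integer slopes away from type $1$ points, it is locally constant outside a finite graph with ends at the zeros and poles of $h$, and its outgoing slopes at any point of type $2$ add up to $0$.

The skeleton $\Sigma\subset Z$ of $\cW$ is the dual graph of $\cW_s$, with edges of length $1/e$. We subdivide every edge at its midpoint, so that $G_K$ acts on $\Sigma$ without reversing any edge. The graph $\Sigma$ contains the skeleton $\Gamma$ of $\cY$, which is the closure of the union of the skeleta of the open annuli reducing to the nodes of $\cY_s$. Writing $l$ for total length, we have
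\[l(\Gamma)=\delta^\st.\]

If $f_1,f_2$ are continuous functions on $\Sigma$ that are affine on each edge, put
\[\langle f_1,f_2\rangle=\sum_\varepsilon l(\varepsilon)\,\partial_\varepsilon f_1\,\partial_\varepsilon f_2,\]
where $\varepsilon$ runs through the edges and $\partial_\varepsilon$ is the slope for any chosen orientation.

A vertical divisor $A$ on $\cW$ defines a function $f_A$ on $Z$ by $f_A(z)=v_z(a)$, where $a$ is an equation of $A$ at the reduction of $z$. It is affine with integer slope on each edge of $\Sigma$, and it factors through the retraction $Z\to\Sigma$. A line bundle $\cL$ on $\cW$ defines a measure $\mu_\cL$, which gives mass $\deg\cL|_W$ to the vertex corresponding to a component $W$ of $\cW_s$. The mass of $\mu_{\cO(A)}$ at a vertex is the sum of the outgoing slopes of $f_A$. Hence
\begin{equation}\label{IntersectionEquation}
\tfrac1e\,\cL\cdot A=\int f_A\,d\mu_\cL,\qquad\int f\,d\mu_{\cO(A)}=-\langle f,f_A\rangle.
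\end{equation}
Let $\mu=\mu_{\omega_\cY}$. It is a positive measure, and its support consists of the vertices given by the components of $\cY_s$.

\begin{defn}\label{FunctionsDefinition}
Set $\phi=f_V$, $\rho=f_R$ and $u=\rho-\phi$. These functions are $G_K$-invariant. For a rational $1$-form $\alpha$, put $v_z(\alpha)=v_z(\alpha/\alpha_0)$, where $\alpha_0$ generates $\omega_\cY$ at the reduction of $z$.
\end{defn}

On $\cW$, the sheaf $\Omega$ maps onto $\olog(-R)=\omega_\cY(V-R)$. Therefore, if the forms $\alpha_j$ generate $\Omega$ at the reduction of $z$ in $\cX$, then
\begin{equation}\label{uEquation}
u(z)=\min_jv_z(\alpha_j).
\end{equation}

\begin{prop}\label{EnergyProposition}
We have
\[2\,\Sw-\kappa(\olog)=2\int u\,d\mu+\langle\rho,\rho\rangle+\langle u,u\rangle.\]
\end{prop}
\begin{proof}
Proposition \ref{SwanProposition} and (\ref{IntersectionEquation}) give
\[\Sw=\tfrac1e\,\omega_\cY(V-R)\cdot R=\int\rho\,d\mu+\langle u,\rho\rangle.\]
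From Definition \ref{KappaDefinition} and (\ref{IntersectionEquation}) we have $\kappa(\olog)=2\int\phi\,d\mu-\langle\phi,\phi\rangle$. It remains to substitute $\phi=\rho-u$.
\end{proof}

\subsection{The skeleton of the normal crossings model}
Let $S\subset C^\an$ be the skeleton of $\cX$ (see \cite{BN}). It is a copy of the dual graph of $D$, and it is a deformation retract of $C^\an$. Its vertices are the valuations given by the components $E_i$. The edge attached to a node $q\in E_i\cap E_j$ consists of the valuations that are monomial in local equations $x,y$ of $E_i,E_j$ at $q$. It is parametrised by the value of $x$.

Recall that $C^\an=Z/G_K$ (\cite[\S1.3]{Ber}). Let $T\subset Z$ be the preimage of $S$, and write $f_i=f_{E_i}$.

\begin{lem}\label{TreesLemma}
The set $T$ is a subgraph of $\Sigma$. The graph $\Sigma/G_K$ is obtained from $S$ by attaching finitely many trees, each at a single point.
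\end{lem}
\begin{proof}
A point above a vertex of $S$ reduces to a generic point of $\cX_s$, hence to a generic point of $\cW_s$. So it is a vertex of $\Sigma$. Let $z$ lie above an interior point of an edge of $S$. As $Z\to C^\an$ is open, the image of any neighbourhood of $z$ contains a segment of that edge. Thus some $f_i$ is not locally constant at $z$, and $z\in\Sigma$. Hence $S$ is contained in $\Sigma/G_K$, and its vertices are vertices of that graph. This proves the first statement.

The deformation retraction of $Z$ onto $\Sigma$ is $G_K$-equivariant, so $\Sigma/G_K$ is also a deformation retract of $C^\an$. Therefore $S\subseteq\Sigma/G_K$ is a homotopy equivalence of connected graphs, which gives the second statement.
\end{proof}

\begin{defn}
An edge of $\Sigma$ is \textit{outer} if it is not contained in $T$. We orient each outer edge so that its image in $\Sigma/G_K$ points away from $S$.

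For an outer edge $\varepsilon$, let $d_\varepsilon$ be the continuous function on $\Sigma$ that vanishes on $T$, has slope $1$ on the edges in the $G_K$-orbit of $\varepsilon$, and has slope $0$ on all other edges. It exists by Lemma \ref{TreesLemma}, and it is non-negative. The \textit{height} $\mathrm{ht}$ is the sum of the functions $d_\varepsilon$ over the orbits of outer edges. We extend it to $Z$ through the retraction onto $\Sigma$.
\end{defn}

The height vanishes on $T$ and its slopes are $0$ or $\pm1$. So every path from a point $z$ to $T$ has length at least $\mathrm{ht}(z)$.

\begin{lem}\label{OuterSlopesLemma}
For every outer edge $\varepsilon$ we have $\partial_\varepsilon f_i=0$ for all $i$, and $\partial_\varepsilon\phi\in\Z_{\geq0}$. Moreover,
\[\int\mathrm{ht}\,d\mu=\sum_{\varepsilon\text{ outer}}l(\varepsilon)\,\partial_\varepsilon\phi.\]
\end{lem}
\begin{proof}
The measure of a line bundle coming from $\cX$ is supported on $T$. Apply this to $\cO(E_i)$ and to $\olog=\omega_\cY(V)$. By (\ref{IntersectionEquation}), every $f$ vanishing on $T$ satisfies
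\[\langle f,f_i\rangle=0,\qquad\langle f,\phi\rangle=\int f\,d\mu.\]
Take $f=d_\varepsilon$, and let $n$ be the size of the orbit of $\varepsilon$. As $f_i$ and $\phi$ are $G_K$-invariant, we get $n\,l(\varepsilon)\,\partial_\varepsilon f_i=0$ and $n\,l(\varepsilon)\,\partial_\varepsilon\phi\geq0$. Taking $f=\mathrm{ht}$ gives the last formula.
\end{proof}

\begin{prop}\label{InnerLengthProposition}
We have $l(T)\leq\sum_qw(q)$, where $q$ runs through the nodes of $D$.
\end{prop}
\begin{proof}
Fix $i\neq j$ and put $m=\gcd(m_i,m_j)$. Let $T_{ij}$ be the union of the edges of $T$ lying above the edges of $S$ that join $E_i$ to $E_j$. On an edge $\varepsilon$ of $T_{ij}$, the function $f_i$ is not constant and $m_if_i+m_jf_j=1$. So $\partial_\varepsilon f_i$ and $\partial_\varepsilon f_j$ are non-zero integers of opposite signs, divisible by $m_j/m$ and $m_i/m$ respectively. On the other edges of $T$ one of $f_i,f_j$ vanishes, and on outer edges both are constant by Lemma \ref{OuterSlopesLemma}. By (\ref{IntersectionEquation}) and the projection formula, the intersection number of $E_i$ and $E_j$ on $\cX$ is
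\[\#(E_i\cap E_j)=-\langle f_i,f_j\rangle\geq\frac{m_im_j}{m^2}\,l(T_{ij}).\]
Thus $l(T_{ij})\leq\sum_{q\in E_i\cap E_j}w(q)$. Now sum over the pairs $\{i,j\}$.
\end{proof}

\subsection{Outer edges}
In the tame case $\Gamma$ is contained in $T$, but in general we must also bound the length of $\Gamma\setminus T$. The first observation is that, away from $T$, the function $u$ is computed by exact forms.

\begin{lem}\label{ExactFormsLemma}
Let $U$ be a connected component of $Z\setminus T$. There are $h_1,h_2\in\C_K(C)$ such that, for all $z\in U$,
\[v_z(h_1)\geq0,\quad v_z(h_2)\geq0,\quad u(z)=\min\{v_z(dh_1),v_z(dh_2)\}.\]
\end{lem}
\begin{proof}
Every point of $U$ reduces to a closed point of $\cX_s$. The set of points reducing to a given closed point is open, so all of $U$ reduces to the same point. Let $x,y$ be parameters there, as in Notation \ref{LogNotation}. By Lemma \ref{OuterSlopesLemma} the functions $f_i$ are constant on $U$. So there is $a\in\C_K^\times$ such that $h_1=x/a$ satisfies $v_z(h_1)=0$ on $U$. Then $v_z(dh_1)=v_z(dx/x)$. If $y=0$ is a component of $D$, define $h_2$ in the same way. Otherwise take $h_2=y$. The formula for $u$ follows from (\ref{uEquation}).
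\end{proof}

\begin{lem}\label{NoResidueLemma}
If $\varepsilon$ is an outer edge contained in $\Gamma$, then $\partial_\varepsilon u$ is a non-zero integer.
\end{lem}
\begin{proof}
The points of $Z$ that retract to the interior of $\varepsilon$ form an open annulus $A$, disjoint from $T$. It is a subannulus of the annulus reducing to a node of $\cY_s$. So it has a coordinate $\tau$ with $v_z(d\tau/\tau)=0$ on $A$. Let $h$ be one of the two functions given by Lemma \ref{ExactFormsLemma} on the component containing $A$. It has no poles on $A$, so it has a Laurent expansion $h=\sum_na_n\tau^n$. Then $dh=\big(\sum_nna_n\tau^n\big)d\tau/\tau$, and for $z$ in the interior of $\varepsilon$,
\[v_z(dh)=\min_{n\neq0}\big(v(na_n)+n\,v_z(\tau)\big).\]
Since $v_z(\tau)$ parametrises $\varepsilon$ by length, $u$ is locally the minimum of finitely many affine functions with non-zero integer slopes. As $u$ is affine on $\varepsilon$, its slope is one of these.
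\end{proof}

The next lemma is a form of the Schwarz lemma.

\begin{lem}\label{SchwarzLemma}
For every $z$ in the support of $\mu$, we have $u(z)\geq\mathrm{ht}(z)$.
\end{lem}
\begin{proof}
The point $z$ reduces to a generic point of $\cY_s$, where $\cY$ is smooth. Hence
\begin{equation}\label{DerivativeEquation}
v_z(dh)\geq v_z(h)\qquad\text{for all }h\in\C_K(C).
\end{equation}
The sheaf $\Omega$ is generated by forms $dh/h$, and by forms $dh$ with $h$ regular. So $u(z)\geq0$ by (\ref{uEquation}), which proves the lemma for $z\in T$.

Suppose $z$ lies in a component $U$ of $Z\setminus T$. By Lemma \ref{ExactFormsLemma}, it suffices to show that $v_z(dh)\geq\mathrm{ht}(z)$ for every non-constant rational function $h$ with non-negative valuation on $U$. The image of $z$ under $h$ is a point of type $2$ in the closed unit disc. Let $a$ be a centre of the corresponding disc, and put $s=v_z(h-a)$. A scalar multiple of $h-a$ reduces to a non-constant function on the residue curve of $z$, and this function has a pole. So there is a direction at $z$ in which the valuation of $h-a$ decreases.

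Follow this direction. By the slope formula we can always continue along a path on which the valuation of $h-a$ has slope at most $-1$, until we reach a pole of $h$. This valuation starts at $s$ and is non-negative on $U$. So the path leaves $U$, and therefore meets $T$, after a length of at most $s$. Using (\ref{DerivativeEquation}) for $h-a$, we conclude that $\mathrm{ht}(z)\leq s\leq v_z(dh)$.
\end{proof}

\begin{prop}\label{OuterLengthProposition}
We have $2\,\Sw-\kappa(\olog)\geq2\,l(\Gamma\setminus T)$.
\end{prop}
\begin{proof}
Proposition \ref{EnergyProposition} and Lemmas \ref{SchwarzLemma} and \ref{OuterSlopesLemma} give
\[2\,\Sw-\kappa(\olog)\ \geq\sum_{\varepsilon\text{ outer}}l(\varepsilon)\Big(2\,\partial_\varepsilon\phi+(\partial_\varepsilon\rho)^2+(\partial_\varepsilon u)^2\Big),\]
and every term of the sum is non-negative. Let $\varepsilon$ be an outer edge in $\Gamma$. Then $(\partial_\varepsilon u)^2\geq1$ by Lemma \ref{NoResidueLemma}. If $\partial_\varepsilon\phi\geq1$, the expression in brackets is at least $3$. If $\partial_\varepsilon\phi=0$, then $\partial_\varepsilon\rho=\partial_\varepsilon u$, and it is at least $2$.
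\end{proof}

\subsection{The Miyaoka--Yau inequality}
We can now put the two estimates together.

\begin{thm}[Local Miyaoka--Yau inequality]\label{MiyaokaYauTheorem}
We have $c_1^2(C)\leq2c_2(C)$. If equality holds, then $\cC_s$ is a multiple of a reduced curve with at most nodal singularities.
\end{thm}
\begin{proof}
Bound the first term of Lemma \ref{SplittingLemma} by Lemma \ref{CombinatorialLemma} and Proposition \ref{InnerLengthProposition}, and the second by Proposition \ref{OuterLengthProposition}. We get
\[2\delta(\cC)-c_1^2(C)\ \geq\ 2\,l(T)+2\,l(\Gamma\setminus T)\ \geq\ 2\,l(\Gamma)=2\delta^\st.\]
This is the required inequality. If it is an equality, then so is the inequality of Lemma \ref{CombinatorialLemma}.
\end{proof}

\section{Conductors and global invariants}\label{ConsequencesSection}
We first restate the two theorems in terms of the base change conductor.

\begin{cor}\label{ConductorCorollary}
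We have $c(J)\leq c_1^2(C)\leq8\,c(J)$ and
\[\tfrac{1}{11}\big(\delta(\cC)-\delta^\st\big)\leq c(J)\leq\tfrac14\big(\delta(\cC)-\delta^\st\big).\]
In particular $\delta^\st\leq\delta(\cC)$, with equality if and only if $C$ is semistable.
\end{cor}
\begin{proof}
The inequalities follow from Theorems \ref{LowerTheorem} and \ref{MiyaokaYauTheorem} and Lemma \ref{NoetherLemma}. They imply that $\delta(\cC)-\delta^\st\geq0$, with equality exactly when $c(J)=0$. The latter holds if and only if $J$ has semi-abelian reduction (\cite{Cha}, \cite{HN}), that is, if and only if $C$ is semistable (\cite[Theorem 2.4]{DM}).
\end{proof}

Now let $X\to B$ be a fibration of a smooth projective surface over a smooth projective curve, over an algebraically closed field. Assume that the generic fibre is smooth and geometrically connected of genus $g\geq2$. Let $B'\to B$ be a Galois cover, of degree $n$, over which it has a stable model $Y\to B'$. The \textit{modular invariants} of the fibration are
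\[\kappa^{\mathrm{mod}}=\tfrac1n\,\omega_{Y/B'}^2,\qquad\lambda^{\mathrm{mod}}=\tfrac1n\deg\lambda_1(Y/B').\]

\begin{cor}\label{SurfaceCorollary}
In every characteristic,
\[K_X^2-8\chi(\cO_X)\leq\kappa^{\mathrm{mod}}-8\lambda^{\mathrm{mod}}.\]
If the fibration is isotrivial, then $K_X^2\leq8\chi(\cO_X)$.
\end{cor}
\begin{proof}
Blowing up decreases the left-hand side, so we may assume that $X$ is relatively minimal. For a closed point $P\in B$, let $C_P$ be the generic fibre over the completed local field at $P$, and let $J_P$ be its Jacobian. Definition \ref{KappaDefinition} and Lemma \ref{NoetherLemma} give
\[\omega_{X/B}^2=\kappa^{\mathrm{mod}}+\sum_Pc_1^2(C_P),\qquad\deg\lambda_1(X/B)=\lambda^{\mathrm{mod}}+\sum_Pc(J_P).\]
If $B$ has genus $g_B$, then
\[K_X^2=\omega_{X/B}^2+8(g-1)(g_B-1),\qquad\chi(\cO_X)=\deg\lambda_1(X/B)+(g-1)(g_B-1).\]
The first assertion follows from $c_1^2(C_P)\leq8\,c(J_P)$. For an isotrivial fibration the map from $B'$ to the coarse moduli space of stable curves is constant, so both modular invariants vanish.
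\end{proof}

\begin{rem}
The smoothness of the generic fibre cannot be dropped. For $p\geq5$, the surfaces of Raynaud \cite{Ray} are fibred in isomorphic cuspidal curves, and they have $K_X^2>8\chi(\cO_X)$.
\end{rem}

Finally, let $C$ be a smooth projective geometrically connected curve of genus $g\geq2$ over a number field $F$. For a prime $\mathfrak{p}$ of $F$, compute the local invariants over the completion of $F_{\mathfrak{p}}^{nr}$, and set
\[\Delta=\frac{1}{[F:\Q]}\sum_{\mathfrak{p}}\delta(\cC_{\mathfrak{p}})\log N\mathfrak{p}.\]
Let $h$ be the Faltings height of the N\'eron model of the Jacobian over $O_F$, and let $\omega^2$ be the Arakelov self-intersection of the dualising sheaf of the minimal regular model. We normalise both by dividing by $[F:\Q]$. Write $\Delta^\st$, $h^\st$ and $\omega^2_\st$ for the same quantities over a finite extension where $C$ is semistable.

\begin{cor}\label{NumberFieldCorollary}
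We have
\[\tfrac1{11}(\Delta-\Delta^\st)\leq h-h^\st\leq\tfrac14(\Delta-\Delta^\st),\qquad\tfrac1{11}(\Delta-\Delta^\st)\leq\omega^2-\omega_\st^2\leq2(\Delta-\Delta^\st).\]
\end{cor}
\begin{proof}
The metrics at infinity do not change under base extension. So $h-h^\st$, $\omega^2-\omega^2_\st$ and $\Delta-\Delta^\st$ are the sums of the local terms $c(J)$, $c_1^2$ and $c_2$ respectively, with weights $\log N\mathfrak{p}/[F:\Q]$. Apply Corollary \ref{ConductorCorollary} and Theorems \ref{LowerTheorem} and \ref{MiyaokaYauTheorem} at each prime.
\end{proof}

\appendix
\section{The Swan conductor as an intersection number}\label{SwanAppendix}
We keep the notation of \S\ref{NormalCrossingsSection} and \S\ref{SkeletaSection}. The sheaf $\Omega$ is invertible on the generic fibre, so it has a second Chern class $c_2^{\mathrm{loc}}(\Omega)$ localised on $\cX_s$. For a curve, the logarithmic conductor formula of Kato and Saito \cite[Theorem 6.2.5]{KS} states that
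\[\Sw=\deg c_2^{\mathrm{loc}}(\Omega).\]
The following evaluation of this class is also essentially contained in \cite[\S5]{KS}. We include the argument for convenience.

\begin{prop}\label{SwanProposition}
On $\cW$ we have $e\cdot\Sw=\olog(-R)\cdot R$.
\end{prop}
\begin{proof}
Locally on $\cX$ there is a resolution
\[0\longrightarrow\cO\xrightarrow{(a_1,a_2)}\cO^2\longrightarrow\Omega\longrightarrow0,\]
with $\mathcal{I}=(a_1,a_2)$, and the map $\Omega\to\olog$ is given by $(-a_2,a_1)$. Let $P\subset\cX$ be the closed subscheme defined by $\mathcal{I}$. The resolution shows that $\Omega|_P$ is locally free of rank $2$, that $\mathcal{N}=\mathcal{T}or_1(\Omega,\cO_P)$ is invertible on $P$, and that
\[\olog|_P\simeq\det(\Omega|_P)\otimes\mathcal{N}^{-1}.\]
Suppose a component $E$ of $D$ is contained in $P$. The residue along $E$ expresses $\Omega|_E$ as an extension of $\cO_E$ by the sheaf of differentials on $E$ with logarithmic poles at the nodes. By adjunction, the latter is $\olog|_E$. Hence $\mathcal{N}$ has degree $0$ on $E$. It follows that the pull-back of $\mathcal{N}$ has degree $0$ on every component of $R$.

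On $\cW$ the vector $(a_1,a_2)$ is the product of an equation of $R$ and a unimodular vector. So the resolution remains exact, and the pull-back $\Omega_\cW$ of $\Omega$ sits in an exact sequence
\[0\longrightarrow\mathcal{N}\otimes\cO_R(R)\longrightarrow\Omega_\cW\longrightarrow\olog(-R)\longrightarrow0.\]
The first localised Chern class of the sheaf on the left is $R$, and the second has degree $-\deg(\mathcal{N}|_R)=0$. By the Whitney formula, $\deg c_2^{\mathrm{loc}}(\Omega_\cW)=\olog(-R)\cdot R$. Since $\cW\to\cX$ is proper of degree $e$, the left-hand side equals $e\cdot\deg c_2^{\mathrm{loc}}(\Omega)$.
\end{proof}

\end{document}
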